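\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mO}{\mathcal{O}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\bt}{\mathbf{t}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}

\title[The Severi inequality in positive characteristic]{The sharp Severi inequality for subvarieties of abelian varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be the normalization of an arbitrary $n$-dimensional subvariety of an abelian variety over an algebraically closed field of characteristic $p>0$. We prove that the volume of $K_X$ is at least $(n+1)!$ times the continuous rank of $K_X$. We also obtain the corresponding inequality for every Weil divisor bounded by a multiple of $K_X$. Smooth ample divisors show that the constant is optimal. There is no restriction on $p$, on the codimension or on the singularities, and wild ramification is allowed. In particular, Reid's inequality $K^2\geq 6\chi$ holds in positive characteristic for surfaces whose canonical model is finite and birational over its Albanese image. The proof combines the Cartier operator with Kneser's theorem on sumsets in a torus.
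\end{abstract}

\maketitle

\section{Introduction}

In [Par05] R. Pardini proved the Severi inequality: a minimal complex surface $S$ of general type and maximal Albanese dimension satisfies $K_S^2\geq 4\chi(\mO_S)$. Barja [Ba15] and Zhang [Zh14] extended it to dimension $n$, where it reads $\vol(K_X)\geq 2\,n!\,\chi(\omega_X)$. Double covers of abelian varieties attain this bound, so one expects a better constant when the Albanese map is birational onto its image. The constant cannot exceed $(n+1)!$, which is the value given by a smooth ample divisor in an abelian variety.

For surfaces this expectation is Reid's conjecture $K_S^2\geq 6\chi(\mO_S)$; see [Re79, Conjecture R.3] and [BPS20, Question 7.13]. Barja, Pardini and Stoppino [BPS20] obtained the constant $\frac52\,n!$ in every dimension, and Du and Ling [DL26] recently proved Reid's conjecture. Both papers work over $\mathbb{C}$.

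Less is known in positive characteristic. Yuan and Zhang [YZ14] proved $K_S^2\geq 4\chi(\mO_S)$ there, and Gu, Sun and Zhou [GSZ22] described the case of equality. We know of no earlier general result with the constant $(n+1)!$ in this setting, even for $n=2$. Two new difficulties appear. The first is that generic vanishing fails [Fi18]. We therefore use, in place of $\chi(\omega_X)$, Barja's \emph{continuous rank}
\[
h^0_a(L):=\min\{h^0(X,\mO_X(L)\otimes a^*\alpha)\;|\;\alpha\in \Pic^0(A)\},
\]
where $a\colon X\to A$ is a morphism to an abelian variety. For a smooth complex variety with $a$ generically finite one has $h^0_a(K_X)=\chi(\omega_X)$. The second difficulty is wild ramification. The proof in [DL26] uses the fact that a curve along which the differential of a map vanishes is contracted. In characteristic $p$ this fails even for maps that are finite and birational onto their image, as $(s,t)\mapsto(s^p,t^2,t^3,st^2)$ shows.

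We follow a different route and prove the following result.

\begin{theorem}\label{main}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $X$ be a normal projective variety of dimension $n\geq1$ over $k$. Let $a\colon X\to A$ be a morphism to an abelian variety which is birational onto its image and contracts no divisor. Let $L$ be a Weil divisor on $X$, and let $r\geq 1$ be a rational number such that $rK_X-L$ is pseudoeffective. Then
\[
\vol(L)\;\geq\;\frac{(n+1)!\;r^n}{r^{n+1}-(r-1)^{n+1}}\;h^0_a(L).
\]
In particular
\[
\vol(K_X)\;\geq\;(n+1)!\;h^0_a(K_X).
\]
If $X$ is a smooth ample divisor in $A$, $r$ is an integer and $L=rK_X$, then equality holds.
\end{theorem}

The theorem applies to the normalization of every subvariety of $A$, since $K_X$ need not be $\mathbb{Q}$-Cartier. For surfaces the continuous rank can be replaced by the Euler characteristic.

\begin{corollary}\label{reid}
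Let $S$ be a minimal surface of general type over $k$. Suppose that the Albanese map of $S$ is birational onto its image and contracts only $(-2)$-curves. Then $K_S^2\geq 6\chi(\mO_S)$, or equivalently $c_1^2(S)\geq c_2(S)$.
\end{corollary}

The volume in Theorem \ref{main} is computed on $X$ itself. When the singularities of $X$ are not canonical, a resolution may have smaller canonical volume, and we do not prove the inequality for that smaller number. For surfaces we obtain it up to an explicit local term (Proposition \ref{surfaces}).

The starting point of the proof is Pardini's covering trick [Par05], in the form given by Barja [Ba15], with the Frobenius morphism in place of a multiplication map. The preimage of $a(X)$ is then a thickening of $a(X)$. We filter it by monomials in the normal directions, as is customary in Hilbert--Kunz theory (see for instance [HM93]). In this way we get many linear series on $X$, indexed by the points of a large cube. The main point is that, whenever some indices add up to the last vertex of the cube, the product of the corresponding series vanishes to high order on a canonical divisor. The Brunn--Minkowski inequality and Kneser's theorem then produce the factor $n+1$.

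The article is arranged as follows.\\
In Section \ref{tools} we collect the facts about continuous ranks, Okounkov bodies and sumsets that we need.\\
In Section \ref{frob} we study the Frobenius neighbourhood of $a(X)$ and prove the vanishing statement just described.\\
In Section \ref{proof} we prove Theorem \ref{main}.\\
In Section \ref{surf} we deal with surfaces.\\
In Section \ref{open} we state some open problems.

\medskip
\noindent\textbf{Notations and conventions.} Enlarging $k$ changes none of the invariants involved, so we assume that $k$ is uncountable. The letter $q$ always denotes a power of $p$ with $q>n+1$. For a Weil divisor $N$ on $X$ we regard $H^0(N)$ as the space of rational functions $f$ with $\dv f+N\geq 0$, together with $0$, and we set $\vol(N)=\limsup_m n!\,h^0(mN)/m^n$. A $\mathbb{Q}$-divisor is \emph{$\mathbb{Q}$-effective} if it is $\mathbb{Q}$-linearly equivalent to an effective one. It is \emph{big} if it is the sum of an ample $\mathbb{Q}$-Cartier divisor and a $\mathbb{Q}$-effective one. It is \emph{pseudoeffective} if its sum with every ample $\mathbb{Q}$-Cartier divisor is big. The Lebesgue measure of $C\subset\mathbb{R}^n$ is written $|C|$.

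\section{Some technical tools}\label{tools}

\subsection{The continuous rank and the Frobenius morphism}
Let $g=\dim A$, and let $F\colon A\to A$ be the absolute Frobenius morphism $f\mapsto f^q$. It is finite and flat of degree $q^g$. The next lemma is the standard multiplicativity of the continuous rank (cf.\ [Ba15]), for an inseparable isogeny.

\begin{lemma}\label{count}
Let $\mF$ be a coherent sheaf on $A$, and let $h$ be the minimum of $h^0(\mF\otimes\alpha)$ for $\alpha\in\Pic^0(A)$. Then $h^0(F^*(\mF\otimes\alpha))=q^gh$ for general $\alpha$.
\end{lemma}

\begin{proof}
Since $k$ is perfect, the projection formula gives
\[
h^0(F^*(\mF\otimes\alpha))=h^0(\mF\otimes\alpha\otimes F_*\mO_A).
\]
The bundle $F_*\mO_A$ is the direct image of the structure sheaf under the isogeny $A^{(1/q)}\to A$, so it is invariant under translations. By [Mu81, Example 3.2] it is the Fourier--Mukai transform of a sheaf $M$ of finite length $q^g$ on $\Pic^0(A)$. Hence
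\[
R\Gamma(A,\mF\otimes\alpha\otimes F_*\mO_A)\cong R\Gamma\big(\Pic^0(A),\,R\Phi(\mF)\otimes^{L}M_\alpha\big),
\]
where $R\Phi(\mF)$ is the transform of $\mF$ and $M_\alpha$ is the translate of $M$ by $\alpha$. On a dense open set all the sheaves $R^i\Phi(\mF)$ are locally free, and there $R^0\Phi(\mF)$ has rank $h$. For general $\alpha$ this open set contains the support of $M_\alpha$, and the claim follows.
\end{proof}

\subsection{Okounkov bodies}
Fix a full flag of subvarieties of $X$, all smooth at a general point of $X$. It defines a valuation $\nu\colon k(X)^*\to\mathbb{Z}^n$, and a finite-dimensional subspace $W\subset k(X)$ satisfies $\dim W=\#\,\nu(W\setminus0)$.

Let $L$ be a big Weil divisor, and let $\Delta$ be the closed convex hull of the points $\nu(f)/m$ with $m\geq1$ and $0\neq f\in H^0(mL)$. If $L'\geq L$ is a Cartier divisor, the spaces $H^0(mL)$ form a graded linear series of $L'$ which contains an ample series. By [LM09, Theorem 2.13], the set $\Delta$ is then compact and
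\begin{equation}\label{ok}
n!\,|\Delta|=\vol(L)>0 .
\end{equation}

\begin{lemma}\label{translate}
Let $N$ be a Weil divisor and $c>0$ a rational number such that $cL-N$ is $\mathbb{Q}$-effective. Then $\nu(H^0(N)\setminus 0)$ lies in a translate of $c\Delta$.
\end{lemma}

\begin{proof}
Choose $m\geq1$ with $mc\in\mathbb{Z}$ and a nonzero $s\in H^0(mcL-mN)$. If $0\neq f\in H^0(N)$, then $f^ms\in H^0(mcL)$. Hence $\nu(f)\in c\Delta-\nu(s)/m$.
\end{proof}

\subsection{Two additive lemmas}

\begin{lemma}\label{digits}
Let $u_1,\dots,u_m\in\{0,\dots,q-1\}$ satisfy $\sum u_i\equiv-1\pmod q$. Then there are integers $0\leq v_i\leq u_i$ such that $\sum v_i=q-1$ and $\binom{u_i}{v_i}\not\equiv0\pmod p$ for all $i$.
\end{lemma}

\begin{proof}
Write each $u_i$ as a sum of powers of $p$ according to its expansion in base $p$, and collect all these powers in one list. Each of them divides $q$.

Suppose that the total is at least $q$, and add the terms in decreasing order. Both $q$ and the current partial sum are divisible by the next term, so the partial sums cannot jump over $q$. Thus some terms add up to exactly $q$, and we delete them. We repeat this until the total is $q-1$.

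Let $v_i$ be the sum of the surviving terms that come from $u_i$. Each digit of $v_i$ is at most the corresponding digit of $u_i$, and we conclude by Lucas' theorem.
\end{proof}

Set $e=g-n$ and $Q=\{0,\dots,q-1\}^e$.

\begin{definition}
A sequence $u^1,\dots,u^m$ of points of $Q$ is \emph{admissible} if $1\leq m\leq n+1$ and every coordinate of $u^1+\dots+u^m$ is congruent modulo $q$ to one of $-1,-2,\dots,-(n+2)$.
\end{definition}

We use the following theorem of Macbeath and Kneser ([Mac53], [Kn56]). If $B_1,B_2$ are non-empty compact subsets of the torus $\mathbb{T}=\mathbb{R}^e/\mathbb{Z}^e$, and $\mu$ is the Haar probability measure, then
\[
\mu(B_1+B_2)\geq\min\{1,\ \mu(B_1)+\mu(B_2)\}.
\]

\begin{lemma}\label{kneser}
Let $\rho\colon Q\to[0,1]$ be a function with $\rho(u^1)+\dots+\rho(u^m)\geq1$ for every admissible sequence. Then
\[
\frac1{q^e}\sum_{u\in Q}(1-\rho(u))^j\leq\frac1{j+1}\qquad\text{for }0\leq j\leq n.
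\]
\end{lemma}

\begin{proof}
We may assume $j\geq1$. For $t\in[0,1]$ let $B_t\subset\mathbb{T}$ be the union of the cubes $q^{-1}(u+[0,1]^e)$ with $\rho(u)<t$. We claim that
\begin{equation}\label{sigma}
\mu(B_{t_0})+\dots+\mu(B_{t_j})\leq1\qquad\text{whenever } t_i\geq 0,\quad t_0+\dots+t_j=1 .
\end{equation}
Let $I$ be the set of indices $i$ with $B_{t_i}\neq\emptyset$; we may assume $I\neq\emptyset$. Suppose that $\sum_{i\in I}B_{t_i}$ contains the point $-q^{-1}(1,\dots,1)$. Then there are $u^i\in Q$ with $\rho(u^i)<t_i$, and $w^i\in[0,1]^e$, such that
\[
\sum_{i\in I}(u^i+w^i)\equiv-(1,\dots,1)\pmod q .
\]
The vector $\sum w^i$ has integer coordinates between $0$ and $n+1$, so $(u^i)_{i\in I}$ is admissible. But $\sum\rho(u^i)<1$, a contradiction. Therefore $\sum_{i\in I}B_{t_i}$ is a proper compact subset of $\mathbb{T}$. Its measure is less than $1$, and the Macbeath--Kneser theorem gives (\ref{sigma}).

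Now average (\ref{sigma}) over the simplex $t_0+\dots+t_j=1$. Each coordinate has density $j(1-t)^{j-1}$ on $[0,1]$, so
\[
\frac1{j+1}\geq\int_0^1\mu(B_t)\,j(1-t)^{j-1}dt=\frac1{q^e}\sum_{u\in Q}\int_{\rho(u)}^1j(1-t)^{j-1}dt=\frac1{q^e}\sum_{u\in Q}(1-\rho(u))^j. \qedhere
\]
\end{proof}

\section{The Frobenius neighbourhood}\label{frob}

\subsection{Leading terms}
Let $a\colon X\to A$ be as in Theorem \ref{main}, and put $Y=a(X)$. Let $(R,\mm)$ be the local ring of $A$ at the generic point of $Y$. It is regular of dimension $e$. Since $a$ is birational onto $Y$, its residue field is $K:=k(X)$. We write $\bar f\in K$ for the class of $f\in R$.

Choose formal coordinates $x_1,\dots,x_g$ at the origin of $A$, and let $\xi_i$ be the invariant $1$-form with value $dx_i$ at the origin. As $Y$ is generically smooth, we can order the coordinates so that
\[
\omega:=a^*(\xi_{e+1}\wedge\dots\wedge\xi_g)\neq0 .
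\]
Then $D:=\dv(\omega)$ is an effective canonical divisor on $X$.

The group law gives, for every local section $f$ of $\mO_A$, a Taylor expansion in the first $e$ coordinates:
\[
f\big(z+(x_1,\dots,x_e,0,\dots,0)\big)=\sum_{\gamma\in\mathbb{N}^e}(\partial_\gamma f)(z)\,x^\gamma .
\]
The $\partial_\gamma$ are differential operators on $\mO_A$, and the expansion is a homomorphism of $k$-algebras. It follows that
\begin{equation}\label{linear}
\partial_\gamma(f_1^qf_2)=f_1^q\,\partial_\gamma f_2\qquad\text{for }\gamma\in Q .
\end{equation}
The operators of order one are invariant vector fields $\partial_1,\dots,\partial_e$. Since $\omega\neq0$, they are transversal to $Y$ at its generic point. So we can choose generators $\theta_1,\dots,\theta_e$ of $\mm$ with $\partial_i\theta_j\equiv\delta_{ij}\pmod\mm$. None of these choices depends on $q$.

Now set
\[
B=R/(\theta_1^q,\dots,\theta_e^q).
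\]
For $s\in K$, let $s^{[q]}\in B$ be the $q$-th power of any lift of $s$ to $R$. By (\ref{linear}), the operators $\partial_\gamma$ with $\gamma\in Q$ act on $B$ and commute with multiplication by $s^{[q]}$. The expansion induces a homomorphism of $k$-algebras
\[
\tau\colon B\longrightarrow K[x_1,\dots,x_e]/(x_1^q,\dots,x_e^q),\qquad \tau(f)=\sum_{\gamma\in Q}\overline{\partial_\gamma f}\;x^\gamma .
\]
It satisfies $\tau(s^{[q]})=s^q$, and $\tau(\theta_j)=x_j$ up to terms of degree at least $2$. Thus $\tau$ is surjective. It is an isomorphism, because both rings have length $q^e$.

Order the exponents first by total degree and then lexicographically. For $0\neq b\in B$, let $c(b)\,x^{u(b)}$ be the term of $\tau(b)$ with the smallest exponent. We call $u(b)\in Q$ the \emph{exponent} and $c(b)\in K^*$ the \emph{coefficient} of $b$. If $u(b)+u(b')\in Q$, then $bb'$ has exponent $u(b)+u(b')$ and coefficient $c(b)c(b')$.

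\begin{lemma}\label{lower}
Let $0\neq b\in B$ have exponent $u$. Let $v\in Q$ satisfy $v_j\leq u_j$ for all $j$, and suppose that $\binom uv:=\prod_j\binom{u_j}{v_j}$ is prime to $p$. Then $\partial_{u-v}b$ has exponent $v$ and coefficient $\binom uv c(b)$.
\end{lemma}

\begin{proof}
Put $d=|u|$ and $\gamma=u-v$, where $|\cdot|$ denotes here the total degree. Lift $b$ to an element $f\in R$ with
\[
f\equiv\sum_{w\in Q,\ |w|=d}f_w\theta^w\pmod{\mm^{d+1}}.
\]
The part of degree $d$ of $\tau(b)$ is $\sum\bar f_wx^w$. In $R[[x]]$ the expansion of $f$ is congruent to $\sum f_w(\theta+x)^w$ modulo $(\mm,x)^{d+1}$. Hence
\[
\partial_\gamma f\equiv\sum_w\binom w\gamma f_w\,\theta^{w-\gamma}\pmod{\mm^{d-|\gamma|+1}} .
\]
We have $\bar f_w=0$ for $w$ smaller than $u$, and $\binom u\gamma=\binom uv\neq0$ in $k$. So the leading term comes from $w=u$.
\end{proof}

Let $E\subset X$ be a prime divisor. We denote by $V_E\subset K$ its valuation ring, and by $O_E\subset R$ the local ring of $A$ at the generic point of $a(E)$. Let $\Lambda_E\subset B$ be the subring of finite sums
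\[
\sum s_i^{[q]}f_i,\qquad s_i\in V_E,\quad f_i\in O_E .
\]
It is stable under $\partial_\gamma$ for $\gamma\in Q$. The reduction map $R\to K$ sends $O_E$ into $V_E$, so
\begin{equation}\label{regular}
\ord_Ec(b)\geq0\qquad\text{for all }0\neq b\in\Lambda_E .
\end{equation}

\subsection{The Cartier operator}
Let $\bt=(q-1,\dots,q-1)$ be the last vertex of $Q$. For elements with this exponent, (\ref{regular}) can be much improved.

We recall the properties of the iterated Cartier operator $\mathcal{C}\colon F_*\omega_Z\to\omega_Z$ of a smooth variety $Z$; see [BK05, Section 1.3]. If $z_1,\dots,z_l$ are \'etale coordinates, every function is uniquely of the form $f=\sum_{0\leq i_j<q}f_i^{\,q}z^i$, and
\[
\mathcal{C}(f\,dz)=f_{(q-1,\dots,q-1)}\,dz,\qquad dz=dz_1\wedge\dots\wedge dz_l .
\]
It follows that a rational top form $\eta$ is regular at a point if and only if $\mathcal{C}(f\eta)$ is regular there for every $f$ in the local ring.

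\begin{lemma}\label{socle}
For every prime divisor $E\subset X$ there is a constant $N_E$, independent of $q$, such that every $b\in\Lambda_E$ with exponent $\bt$ satisfies
\[
\ord_Ec(b)\geq(q-1)\ord_E\omega-N_E .
\]
\end{lemma}

\begin{proof}
Let $\Omega=\xi_1\wedge\dots\wedge\xi_g$, and define $T\colon R\to R$ by $\mathcal{C}(f\Omega)=T(f)\Omega$. We have $T(f_1^qf_2)=f_1T(f_2)$ and $T(O_E)\subset O_E$. So $T$ induces a map $\bar T\colon B\to K$ with $\bar T(\Lambda_E)\subset V_E$. We first show that
\begin{equation}\label{residue}
\bar T(b)\,\omega=\mathcal{C}\big(c(b)\,\omega\big)\qquad\text{if }u(b)=\bt,
\end{equation}
where the operator on the right is that of $X$.

Choose $y_1,\dots,y_n\in R$ lifting a separating transcendence basis of $K$. Then $\theta,y$ are \'etale coordinates at the generic point of $Y$, and $\Omega=w\,d\theta\wedge dy$ with $w\in R^*$. Contracting with $\partial_1,\dots,\partial_e$ and restricting to $Y$, we find $\omega=\bar w\,d\bar y$. If $u(b)=\bt$, then $b$ is the class of $\tilde c\,\theta^{\bt}$, where $\tilde c$ lifts $c(b)$. Write
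\[
\tilde c\,w=\sum_{i,j} f_{ij}^{\,q}\,\theta^iy^j
\]
with all exponents less than $q$. Let $f$ be the coefficient $f_{ij}$ with $i=0$ and $j=(q-1,\dots,q-1)$. The coordinate formula gives $\mathcal{C}(\tilde c\,\theta^{\bt}\Omega)=f\,d\theta\wedge dy$ on $A$, and $\mathcal{C}(c(b)\omega)=\bar f\,d\bar y$ on $X$. This proves (\ref{residue}).

Next let $O'\subset K$ be the image of $O_E$, that is, the local ring of $Y$ along $a(E)$. Since $E$ is not contracted, $O'$ has dimension one, and $V_E$ is a localization of its normalization $O''$. Choose $0\neq\delta\in O'$ with $\delta O''\subset O'$. Every $s\in V_E$ is a quotient $s_1/s_2$ with $s_1,s_2\in O''$ and $s_2\in V_E^*$. Hence
\[
\delta s=s_2^{-q}\cdot\delta s_1s_2^{q-1}
\]
is the image in $K$ of an element of $\Lambda_E$.

Now let $b\in\Lambda_E$ have exponent $\bt$ and coefficient $c$. Multiplying $b$ by the element just found and applying (\ref{residue}), we get
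\[
\mathcal{C}(s\,\delta c\,\omega)\in V_E\,\omega\qquad\text{for all }s\in V_E .
\]
Let $\pi$ be a uniformizer of $V_E$ and let $l=\ord_E\omega$. The last formula says that $\mathcal{C}(s\,\pi^{-ql}\delta c\,\omega)$ is regular along $E$ for all $s\in V_E$. Since $X$ is smooth at the generic point of $E$, the form $\pi^{-ql}\delta c\,\omega$ is regular along $E$. Thus $\ord_Ec\geq(q-1)l-\ord_E\delta$.
\end{proof}

\begin{proposition}\label{local}
For every prime divisor $E\subset X$ there is a constant $N'_E$, independent of $q$, with the following property. If $b_1,\dots,b_m$ are nonzero elements of $\Lambda_E$ whose exponents form an admissible sequence, then
\[
\sum_{i=1}^m\ord_Ec(b_i)\geq q\,\ord_E\omega-N'_E .
\]
\end{proposition}

\begin{proof}
Choose $f\in O_E\setminus\mm$, independently of $q$, such that $f\theta_j\in O_E$ for all $j$. By admissibility there is $u^0\in\{0,\dots,n+1\}^e\subset Q$ with
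\[
u^0+u(b_1)+\dots+u(b_m)\equiv\bt\pmod q .
\]
The element $b_0=\prod_j(f\theta_j)^{u^0_j}$ of $\Lambda_E$ has exponent $u^0$, and $\ord_Ec(b_0)\leq e(n+1)\ord_E\bar f$.

Apply Lemma \ref{digits} in each coordinate. We get $v^0,\dots,v^m\in Q$ with $\sum v^i=\bt$, such that each $\binom{u(b_i)}{v^i}$ is prime to $p$. By Lemma \ref{lower}, the element
\[
b=\prod_{i=0}^m\partial_{u(b_i)-v^i}\,b_i\ \in\Lambda_E
\]
has exponent $\bt$, and its coefficient is a nonzero constant times $\prod_{i=0}^m c(b_i)$. The claim now follows from Lemma \ref{socle}.
\end{proof}

\begin{remark}
The hypothesis that $a$ contracts no divisor is used only in Lemma \ref{socle}, to find the element $\delta$. The ramification of $a$ along $E$, tame or wild, affects only the constants $N_E$ and $N'_E$.
\end{remark}

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{The spaces of coefficients}
Put $h=h^0_a(L)$; we may assume $h>0$. For each $q$ choose $\alpha$ as in Lemma \ref{count} for the sheaf $a_*\mO_X(L)$. Let $P$ be a Cartier divisor with $\mO_X(P)\cong a^*\alpha$. It depends on $q$, but it is always numerically trivial. The space
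\[
M=H^0\big(A,\;F^*a_*\mO_X(L+P)\big)
\]
has dimension $q^gh$.

The sheaf $a_*\mO_X(L+P)$ is contained in the constant sheaf $K$ on $Y$. Since $F$ is flat, $M$ is a subspace of $K\otimes_{R,F}R=B$. Over an affine open set $U\subset A$ meeting $Y$, an element of $M$ is a finite sum $\sum s_i^{[q]}f_i$, where $f_i\in\mO_A(U)$ and $s_i$ is a section of $L+P$ over $a^{-1}(U)$. Therefore, if $E$ is a prime divisor with uniformizer $\pi$ and with multiplicity $l$ in $L+P$, then
\begin{equation}\label{lattice}
(\pi^l)^{[q]}\,M\subset\Lambda_E .
\end{equation}

For $u\in Q$ define
\[
W_u=\{c(b)\;|\;0\neq b\in M,\ u(b)=u\}\cup\{0\}\subset K .
\]
These are the graded pieces of the filtration of $M$ by exponents. So they are $k$-vector spaces, and
\begin{equation}\label{total}
\sum_{u\in Q}\dim W_u=q^gh .
\end{equation}

\begin{proposition}\label{global}
We have $W_u\subset H^0(q(L+P))$ for all $u\in Q$. Moreover there is an effective divisor $Z$, independent of $q$, such that
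\[
W_{u^1}\cdots W_{u^m}\subset H^0\big(mq(L+P)-qD+Z\big)
\]
for every admissible sequence $u^1,\dots,u^m$.
\end{proposition}

\begin{proof}
Multiplication by $(\pi^l)^{[q]}$ preserves exponents and multiplies coefficients by $\pi^{ql}$. So the first statement follows from (\ref{lattice}) and (\ref{regular}). For the second, we use Proposition \ref{local} along the finitely many components $E$ of $D$, and (\ref{regular}) along all other prime divisors. We may take the constants $N'_E$ to be non-negative integers, and we set $Z=\sum_{E\subset D}N'_EE$.
\end{proof}

\begin{lemma}
The divisor $L$ is big.
\end{lemma}

\begin{proof}
The set $Q$ has $q^{g-n}$ elements. So (\ref{total}) and Proposition \ref{global} give $h^0(q(L+P))\geq q^n$.

Choose a Cartier divisor $L'\geq L$, and an effective ample Cartier divisor $H$ having no component in common with $L'-L$. Let $\Theta$ be the square of an ample line bundle on $A$, so that $\Theta\otimes\beta$ is globally generated for all $\beta\in\Pic^0(A)$. Multiplying by a general section of $\Theta\otimes\alpha^{-q}$, we get
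\[
h^0\big(\mO_H(q(L'+P))\big)\leq h^0\big(\mO_H(qL')\otimes a^*\Theta\big)=O(q^{n-1}).
\]
Hence for large $q$ some nonzero section of $q(L+P)$ vanishes on $H$. Then $qL$ is linearly equivalent to the sum of the ample divisor $H-qP$ and an effective divisor.
\end{proof}

\subsection{The volume estimate}
Let $\Delta$ be the Okounkov body of $L$, and fix a rational number $0<\varepsilon<1$. If $W_u\neq0$, let $C_u\subset\mathbb{R}^n$ be the convex hull of $\nu(W_u\setminus0)$, and define $\lambda_u\geq0$ by
\[
|C_u|=(q\lambda_u)^n\,|\Delta| .
\]
If $W_u=0$, put $\lambda_u=0$.

The divisor $\varepsilon L-P$ is big. By Proposition \ref{global} and Lemma \ref{translate}, the set $C_u$ lies in a translate of $(1+\varepsilon)q\Delta$. In particular $\lambda_u\leq1+\varepsilon$. The number of lattice points in $C_u$ is at most the measure of $C_u+[0,1]^n$. So the monotonicity of mixed volumes gives
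\begin{equation}\label{points}
\dim W_u\leq q^n\lambda_u^n\,|\Delta|+c_0\,q^{n-1},
\end{equation}
with $c_0$ depending only on $\Delta$.

\begin{lemma}\label{bm}
If $q$ is large enough, then every admissible sequence $u^1,\dots,u^m$ with all $W_{u^i}\neq0$ satisfies
\[
\lambda_{u^1}+\dots+\lambda_{u^m}\leq m-\frac1r+\varepsilon .
\]
\end{lemma}

\begin{proof}
Since $D$ is a canonical divisor, $D-\frac1rL$ is pseudoeffective. So $D-\frac1rL+\varepsilon L$ is big, and we write it as $2H+G$ with $H$ an ample $\mathbb{Q}$-Cartier divisor and $G$ a $\mathbb{Q}$-effective one. Then
\[
\Big(m-\frac1r+\varepsilon\Big)qL-\big(mq(L+P)-qD+Z\big)=q(H-mP)+(qH-Z)+qG .
\]
The first summand is ample for every $P$, and the second is $\mathbb{Q}$-effective for large $q$. By Proposition \ref{global} and Lemma \ref{translate}, the Minkowski sum $C_{u^1}+\dots+C_{u^m}$ lies in a translate of $(m-\frac1r+\varepsilon)q\Delta$. We conclude by the Brunn--Minkowski inequality
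\[
|C_{u^1}|^{1/n}+\dots+|C_{u^m}|^{1/n}\leq|C_{u^1}+\dots+C_{u^m}|^{1/n}. \qedhere
\]
\end{proof}

We can now finish the proof. Take $q$ large, and define $\rho\colon Q\to[0,1]$ by
\[
\rho(u)=\min\{1,\ r(1+\varepsilon-\lambda_u)\} .
\]
Note that $\rho(u)=1$ if $W_u=0$. Let $u^1,\dots,u^m$ be admissible. If $\rho(u^i)<1$ for all $i$, then Lemma \ref{bm} gives
\[
\sum_i\rho(u^i)=r\Big(m+m\varepsilon-\sum_i\lambda_{u^i}\Big)\geq1 .
\]
If some $\rho(u^i)$ equals $1$, the same inequality is trivial. So Lemma \ref{kneser} applies to $\rho$.

By the definition of $\rho$ we have
\[
\lambda_u\leq\Big(1+\varepsilon-\frac1r\Big)+\frac{1-\rho(u)}r ,
\]
and both summands are non-negative. Expanding the $n$-th power and using Lemma \ref{kneser}, we obtain
\[
\frac1{q^e}\sum_{u\in Q}\lambda_u^n\leq\sum_{j=0}^n\binom nj\Big(1+\varepsilon-\frac1r\Big)^{n-j}\frac{r^{-j}}{j+1}=\int_0^1\Big(1+\varepsilon-\frac tr\Big)^ndt .
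\]
Since $g=n+e$, formulae (\ref{total}) and (\ref{points}) now yield
\[
h\leq|\Delta|\int_0^1\Big(1+\varepsilon-\frac tr\Big)^ndt+\frac{c_0}q .
\]
Let $q\to\infty$ and then $\varepsilon\to0$. By (\ref{ok}),
\[
h\leq\frac{\vol(L)}{n!}\cdot\frac{r^{n+1}-(r-1)^{n+1}}{(n+1)\,r^n},
\]
which is the inequality of Theorem \ref{main}.

\subsection{Sharpness}
Let $X$ be a smooth ample divisor in an abelian variety $A$ of dimension $n+1$, and let $r\geq1$ be an integer. Then $K_X=X|_X$, so $\vol(rK_X)=r^nX^{n+1}$. For nontrivial $\alpha\in\Pic^0(A)$, consider the sequence
\[
0\to\mO_A((r-1)X)\otimes\alpha\to\mO_A(rX)\otimes\alpha\to\mO_X(rK_X)\otimes\alpha\to0 .
\]
The first two sheaves have no higher cohomology. By Riemann--Roch on $A$,
\[
h^0_a(rK_X)=\big(r^{n+1}-(r-1)^{n+1}\big)\frac{X^{n+1}}{(n+1)!}.
\]
So equality holds, and the proof of Theorem \ref{main} is complete. \qed

\section{The case of surfaces}\label{surf}

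Let $S$ be a minimal surface of general type over $k$ whose Albanese map is birational onto its image. Let $X$ be the normalization of the image and $a\colon X\to A$ the induced finite map. The morphism $f\colon S\to X$ is the minimal resolution of $X$.

For a singular point $x\in X$, let $p_g(x)$ be the length of $(R^1f_*\mO_S)_x$. Let $Z_x$ be the $\mathbb{Q}$-divisor supported on $f^{-1}(x)$ such that $(K_S+Z_x)\cdot E=0$ for every curve $E\subset f^{-1}(x)$. It is effective, because $K_S$ is nef.

\begin{proposition}\label{surfaces}
With these notations,
\[
K_S^2\;\geq\;6\chi(\mO_S)+\sum_{x\in\operatorname{Sing}X}\big(6p_g(x)+Z_x^2\big).
\]
\end{proposition}

\begin{proof}
Mumford's numerical pullback of $K_X$ is $N=K_S+\sum Z_x$, which is nef. By Sakai's projection formula [Sa84, Theorem 2.1] we have $H^0(X,mK_X)=H^0(S,\lfloor mN\rfloor)$. Hence
\[
\vol(K_X)=N^2=K_S^2-\sum Z_x^2 .
\]
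The surface $X$ is Cohen--Macaulay, with dualizing sheaf $\omega_X=\mO_X(K_X)$. For general $\alpha$ the bundle $a^*\alpha$ is numerically trivial and nontrivial. By Serre duality, $h^2(\omega_X\otimes a^*\alpha)=0$ and $\chi(\omega_X\otimes a^*\alpha)=\chi(\mO_X)$. Therefore
\[
h^0_a(K_X)\geq\chi(\mO_X)=\chi(\mO_S)+\sum p_g(x),
\]
where the equality comes from the Leray spectral sequence. Now apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{reid}]
If only $(-2)$-curves are contracted, then $X$ has at most rational double points. So $p_g(x)=0$ and $Z_x=0$ for all $x$, and Proposition \ref{surfaces} gives $K_S^2\geq6\chi(\mO_S)$. The second form of the inequality follows from Noether's formula.
\end{proof}

\begin{remark}
More generally, Reid's inequality holds as soon as $-Z_x^2\leq6p_g(x)$ at every singular point of $X$. This covers simple elliptic singularities of degree at most $6$. It also covers cones over smooth plane curves of degree $m\geq2$, for which
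\[
6p_g(x)+Z_x^2=m(m-1)(m-2)-m(m-2)^2=m(m-2).
\]
It does not cover rational singularities of multiplicity at least $3$.
\end{remark}

\section{Open problems}\label{open}

\noindent\textbf{Problem 1.} Decide whether $K_S^2\geq6\chi(\mO_S)$ holds in positive characteristic for every minimal surface of general type with birational Albanese map, as it does over $\mathbb{C}$ by [DL26].

\medskip
\noindent\textbf{Problem 2.} Decide whether Theorem \ref{main} remains true when $a$ contracts divisors. Lemma \ref{socle} fails for such divisors, so a further idea is needed.

\medskip
\noindent\textbf{Problem 3.} Classify the varieties in Theorem \ref{main} with $\vol(K_X)=(n+1)!\,h^0_a(K_X)>0$.

\end{document}
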